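\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{example}{Example}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\HH{\mathcal{H}}
\newcommand\eps{\varepsilon}
\newcommand\id{{\operatorname{id}}}
\newcommand\wt{\operatorname{wt}}

\begin{document}

\title{A short proof of the structure theorem for approximate groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $K\geq 1$. Breuillard, Green and Tao showed that if $A$ is a finite $K$-approximate group, in a group or in a local group, then $A^4$ contains a coset nilprogression in normal form, of bounded rank and step, whose size is comparable to that of $A$.

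We give a short, self-contained proof of this theorem, using no ultraproducts, no Lie groups and nothing from the solution of Hilbert's fifth problem. We first maximise an explicit function on a finite-dimensional sphere. The maximiser, together with boundedly many eigenvectors of an associated symmetric matrix, provides Euclidean coordinates in which multiplication agrees with addition up to a bilinear error. Basis reduction in these coordinates then produces the nilprogression. All the bounds are effective.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\textsc{Approximate groups.} A finite symmetric subset $A$ of a group is a subgroup exactly when $A\cdot A=A$. Many questions in additive combinatorics and in geometry lead to sets for which $A\cdot A$ is only covered by a few translates of $A$, and one would like to know what algebraic structure survives. The following definition is due to Tao \cite{tao-product}. We state it, as in \cite{bgt}, for subsets of a \emph{local} group, where the product is only partially defined. The little that we need about local groups is in Appendix \ref{local-sec}, and no idea will be missed by a reader who takes the ambient object to be an ordinary (\emph{global}) group.

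\begin{definition}[Approximate groups]
Let $A$ be a finite subset of a local group, with $\id\in A=A^{-1}$ and with $A^{200}$ well-defined. For $K\geq 1$, we call $A$ a \emph{$K$-approximate group} if $A^2\subseteq XA$ for some symmetric set $X\subseteq A^3$ with at most $K$ elements.
\end{definition}

\begin{example}[Subgroups and intervals]
Finite subgroups satisfy the definition with $K=1$, and intervals $\{-N,\dots,N\}\subseteq\Z$ satisfy it with $K=2$.
\end{example}

\begin{example}[Nilpotent examples]
Word balls in the discrete Heisenberg group are $K$-approximate groups, with $K$ independent of the radius. So are their preimages under a surjective homomorphism with finite kernel.
\end{example}

Helfgott and Lindenstrauss conjectured that finite groups and nilpotent groups account for all examples. Breuillard, Green and Tao proved this, and the simplest version of their result is as follows \cite[Theorem 1.6]{bgt}.\footnote{We write $X=O_K(Y)$, $X\ll_K Y$ or $Y\gg_K X$ if $|X|\leq CY$ with $C$ depending only on $K$, and likewise for other subscripts. Our conventions are $g^h=h^{-1}gh$ and $[g,h]=g^{-1}h^{-1}gh$.}

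\begin{theorem}[Main theorem, simple form]\label{simple}
Suppose that $A$ is a $K$-approximate group in a global group $G$. There are subgroups $H\lhd G_0\leq G$, with $H$ finite, such that
\begin{enumerate}
\item $A$ meets only $O_K(1)$ left cosets of $G_0$;
\item $G_0/H$ is nilpotent of step $O_K(1)$ and has $O_K(1)$ generators;
\item $H\subseteq A^4$, and $G_0$ is generated by a subset of $A^4$.
\end{enumerate}
\end{theorem}

Our purpose is to give a much simpler proof of this statement and of the full theorem behind it, which is Theorem \ref{main} below. The tools are Lagrange multipliers, the spectral theorem for real symmetric matrices and the pigeonhole principle.\vspace{11pt}

\textsc{Earlier work.} The abelian case goes back to Freiman \cite{freiman}, Ruzsa \cite{ruzsa} and Green and Ruzsa \cite{green-ruzsa}. The general case was opened up by Hrushovski \cite{hrush}, who attached a Lie group to an ultraproduct of approximate groups.

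The proof in \cite{bgt} builds on this in four stages. An ultraproduct is modelled by a locally compact local group. The theorem of Gleason and Yamabe \cite{gleason,yamabe}, in Goldbring's local form \cite{goldbring}, turns the model into a Lie group. Gleason's lemmas are then proved afresh for an escape norm on the approximate group. Finally one inducts on the dimension of the Lie group, repeatedly taking local quotients and lifting progressions through them.

The later accounts \cite{breuillard,dries,tao-book} also rest on a Lie model and on Gleason's lemmas, and we know of no previous proof that avoids them. These proofs give no explicit bound in Theorem \ref{simple}(i). Effective arguments are known in special classes of groups, such as residually nilpotent groups \cite{tointon}. Jing, Kong and Roy \cite{jkr} recently asked for one in groups of bounded exponent.

Here the first three stages are replaced by a single extremal problem (\S\ref{chart-sec}), and the fourth by a direct choice of generators (\S\ref{basis-sec}). The extremal problem, and the use made of it in Lemma \ref{key}, appear to be new. Several other ingredients have a long history.
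\begin{itemize}
\item Lemma \ref{ap} is a form of the almost-periodicity results of Sanders \cite{sanders} and Croot and Sisask \cite{croot-sisask}. We prove it by a familiar compactness argument.
\item Extracting a finite-dimensional space from an integral operator is the method of Peter and Weyl \cite{peter-weyl}. Kleiner \cite{kleiner} and Ozawa \cite{ozawa} used finite-dimensional representations to remove Hilbert's fifth problem from the proof of Gromov's polynomial growth theorem. Our eigenspace estimate is the standard one of Davis and Kahan \cite{davis-kahan}.
\item Sharing two differences between the two factors of an inner product, as in \eqref{second}, is Gleason's device \cite{gleason}. Near-extremisers of convolution inequalities were related to subgroups by Fournier \cite{fournier}.
\item Deriving nilpotence from shrinking commutators goes back to Bieberbach \cite{bieberbach}, and is central to \cite{bgt}. Our choice of generators is modelled on the reduction of Korkine and Zolotareff \cite{kz} and on Gromov's short bases (see \cite{buser-karcher}).
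\end{itemize}

\begin{remark}[Bounds]
Our constants are effective, though large; see Remark \ref{bounds}. A supplement to the main theorem, \cite[Theorem 2.12]{bgt}, gives much smaller bounds for the rank and step in global groups when $A^4$ is replaced by a higher power of $A$. We do not reprove that supplement.
\end{remark}

\section{Coset nilprogressions and the full statement}

The definitions in this section are those of \cite[\S 2]{bgt}.

\begin{definition}[Nilprogressions]
Take elements $u_1,\dots,u_r$ of a local group and reals $N_1,\dots,N_r>0$. Consider the words in $u_1^{\pm1},\dots,u_r^{\pm1}$ in which, for each $i$, the letters $u_i^{\pm1}$ occur at most $N_i$ times in total. If all these words are well-defined, the set of their values is written $P(u_1,\dots,u_r;N_1,\dots,N_r)$ and called a \emph{progression of rank $r$}.

The \emph{iterated commutators} of degree $1$ are the $u_i^{\pm1}$. If $g,h$ are iterated commutators of degrees $j,k$, then $[g,h]$ is one of degree $j+k$. The progression is a \emph{nilprogression of step $s$} if all iterated commutators of degree $s+1$ are well-defined and trivial.
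\end{definition}

\begin{definition}[Normal form]\label{normal}
A progression $Q=P(u_1,\dots,u_r;N_1,\dots,N_r)$ is in \emph{$C$-normal form} if it has the following three properties.
\begin{enumerate}
\item (Upper-triangular form) For $i<j$ and any signs,
\[ [u_i^{\pm1},u_j^{\pm1}]\in P\Big(u_{j+1},\dots,u_r;\frac{CN_{j+1}}{N_iN_j},\dots,\frac{CN_r}{N_iN_j}\Big).\]
\item (Local properness) Different integer vectors $(n_i)$ with $|n_i|\leq N_i/C$ give different products $u_1^{n_1}\cdots u_r^{n_r}$.
\item (Volume bound) The ratio of $|Q|$ to $\prod_i(2\lfloor N_i\rfloor+1)$ lies in $[1/C,C]$.
\end{enumerate}
\end{definition}

\begin{definition}[Coset nilprogressions]
Let $H$ be a finite subgroup of a local group, and let $\pi:W\to W/H$ be a local quotient by $H$, as in Appendix \ref{local-sec}. A \emph{coset nilprogression} is a set $\pi^{-1}(Q)$, where $Q$ is a nilprogression in $W/H$. Its rank and step, and the property of being in $C$-normal form, are those of $Q$.
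\end{definition}

Here is the result to be proved. It is \cite[Theorem 2.10]{bgt}.

\begin{theorem}[Main theorem]\label{main}
For every $K$-approximate group $A$ there is a coset nilprogression $P\subseteq A^4$ in $O_K(1)$-normal form, with rank and step $O_K(1)$, such that $|P|\gg_K|A|$.
\end{theorem}

\begin{proof}[Proof that Theorem \ref{main} implies Theorem \ref{simple}]
Let $G_0$ be the group generated by $P$. It contains and normalises the finite group $H\subseteq P$, and (iii) is clear. The group $G_0/H$ is generated by those $u_i$ with $N_i\geq1$. By induction on $k$, their iterated commutators of degree $s+1-k$ lie in the $k$th term of the upper central series of $G_0/H$. Taking $k=s$ gives (ii). Each coset $aG_0$ with $a\in A$ contains the subset $aP$ of $A^5$, so there are at most $|A^5|/|P|\leq K^4|A|/|P|$ such cosets. This gives (i).
\end{proof}

\section{An outline of the argument}

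The proof is organised around one notion, which takes over the roles of both the Lie model and the escape norm. We write $|\cdot|$ for the Euclidean norm on $\R^d$.

\begin{definition}[Charts]\label{chart}
Let $A$ be an approximate group and let $d\geq1$. Given a map $D:A^8\to\R^d$, put
\[ \|g\|:=|Dg|,\qquad B(t):=\{g\in A^8:\|g\|\leq t\}.\]
We call $D$ a \emph{chart of dimension $d$} if
\begin{enumerate}
\item $\|\id\|=0$, and $\|g^{-1}\|=\|g\|$ for all $g\in A^8$;
\item $B(1)\subseteq A^4$;
\item $|D(gh)-Dg-Dh|\leq\|g\|\,\|h\|$ for all $g,h\in B(1)$.
\end{enumerate}
\end{definition}

For $A=\{-N,\dots,N\}$ one may take $Dn=n/N$. For a finite group of orthogonal matrices one may take $Dg=g-1$, since $gh-1=(g-1)+(h-1)+(g-1)(h-1)$. Theorem \ref{main} follows immediately from the next two statements.

\begin{theorem}[Charts exist]\label{exist}
Every $K$-approximate group $A$ has a chart of dimension $O_K(1)$ such that $|B(t)|\gg_{K,t}|A|$ for all $t>0$.
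\end{theorem}

\begin{theorem}[Charts contain nilprogressions]\label{nil}
Given a chart of dimension $d$, there is a coset nilprogression $P$ in $O_d(1)$-normal form, of rank at most $d$ and step at most $2^d$, such that $B(t)\subseteq P\subseteq B(1)$ for some $t\gg_d1$.
\end{theorem}

To find a chart we imitate the matrix example. Take a few functions $v_i$, and let $Dg$ be a multiple of the matrix $(\langle gv_i-v_i,v_j\rangle)_{i,j}$. The error in (iii) is bounded by products of displacements $\|gv_i-v_i\|_2$. So we need the displacements to be controlled by their inner products with the $v_j$. This is automatic if the $v_i$ form an orthonormal basis of an invariant subspace, but no such subspace is available in general.

Instead we find a function $v_0$ that is obtained by smoothing a Lipschitz function of itself. Its displacement is then controlled by a smoothed version of that same displacement, and the smoothing operator has only boundedly many large eigenvalues. The corresponding eigenvectors are the other $v_i$. They in turn stay close to their own span, because translation moves the operator no faster than it moves $v_0$.

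For Theorem \ref{nil}, we factor out the elements of norm zero and treat the image of $D$ as if it were a lattice. In a reduced basis, every small element $g$ is a word whose letters have total norm $O_d(\|g\|)$. A commutator is much smaller than its entries, so it can only involve shorter letters. Nilpotence and the normal form both come from this.

Theorem \ref{exist} is proved in \S\S\ref{ap-sec}--\ref{chart-sec}, and Theorem \ref{nil} in \S\S\ref{gleason-sec}--\ref{end-sec}.

\section{Almost-periodicity}\label{ap-sec}

In this section and the next, $A$ is a $K$-approximate group, and we may assume that $K\geq2$. Since $A^k\subseteq X^{k-1}A$, we have $|A^k|\leq K^{k-1}|A|$ for $k\leq6$.

Write $\int F(x)\,dx:=|A|^{-1}\sum_xF(x)$. Let $\HH$ be the finite-dimensional space of real functions on $A^{30}$, with inner product $\langle v,v'\rangle:=\int v(x)v'(x)\,dx$ and norm $\|\cdot\|_2$. If $g\in A^k$ and $v$ is supported on $A^l$, where $k+l\leq30$, the translate $gv$ is given by $(gv)(gx)=v(x)$ for $x\in A^l$, and is zero elsewhere. Within this range translation preserves inner products and $g(hv)=(gh)v$. We shall never leave this range. Put
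\[ f*1_A:=\int f(x)\,x1_A\,dx,\]
so that $g(f*1_A)=(gf)*1_A$.

\begin{lemma}[Almost-periods]\label{ap}
Let $M\geq1$ and $0<\eta\leq1$. Suppose that $v_i=f_i*1_A$ for $1\leq i\leq m$, where $f_i$ is supported on $A^5$ and $\|f_i\|_2\leq M$. Then at least $\exp(-m(KM/\eta)^{O(1)})|A|$ elements $g\in A^2$ satisfy $\|gv_i-v_i\|_2\leq\eta$ for all $i$.
\end{lemma}

\begin{proof}
On functions supported on $A^6$, the operator $f\mapsto f*1_A$ has squared Hilbert--Schmidt norm $|A^6|/|A|\leq K^5$. So at most $n:=16K^5M^2/\eta^2$ of its singular values exceed $\eta/(4M)$. The image of the ball of radius $M$ therefore lies within $\eta/4$ of a ball of radius $K^{5/2}M$ in a subspace of dimension at most $n$. Hence this image can be split into $\exp((KM/\eta)^{O(1)})$ pieces of diameter at most $\eta$.

For $a\in A$, each $av_i=(af_i)*1_A$ lies in one of the pieces. By the pigeonhole principle there is a set $A'\subseteq A$ of the required size with $\|av_i-bv_i\|_2\leq\eta$ for all $a,b\in A'$ and all $i$. Take the elements $g=a^{-1}b$, with $a\in A'$ fixed and $b\in A'$ varying.
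\end{proof}

The function $1_A*1_A$ has integral $1$ and is supported on $A^2$, so its norm is at least $K^{-1/2}$ by Cauchy--Schwarz. Normalising it gives a unit vector
\begin{equation}\label{psi}
\psi=f_0*1_A,\qquad f_0:=1_A/\|1_A*1_A\|_2,\qquad \|f_0\|_2\leq K^{1/2},
\end{equation}
supported on $A^2$. The exponent $4$ in the main theorem comes from the following observation.

\begin{lemma}[Overlap]\label{overlap}
Let $\phi\in\HH$ be a unit vector and let $x,y\in A^{20}$. If $\langle x\psi,\phi\rangle+\langle y\psi,\phi\rangle>\sqrt2$, then $x^{-1}y\in A^4$.
\end{lemma}

\begin{proof}
We have $\|x\psi+y\psi\|_2^2>2$, so $\langle x\psi,y\psi\rangle>0$. Thus $xA^2$ meets $yA^2$.
\end{proof}

\section{Construction of a chart}\label{chart-sec}

\textsc{An extremal function.} We write $t_+:=\max(t,0)$.

\begin{proposition}\label{extremal}
There are a unit vector $\phi$ supported on $A^6$ and a number $\lambda\gg_K1$ with the following property. The function
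\[ \omega(x):=\big(\langle x\psi,\phi\rangle-\tfrac34\big)_+\qquad(x\in A^{20})\]
is positive at $\id$, is supported on $A^4$, and satisfies
\begin{equation}\label{el}
\lambda\phi=\int\omega(x)^2\,x\psi\,dx.
\end{equation}
\end{proposition}

\begin{proof}
Let $\phi$ maximise the continuously differentiable function
\[ J(\phi):=\int_{A^4}\big(\langle x\psi,\phi\rangle-\tfrac34\big)_+^3\,dx\]
on the unit sphere of $\HH$. By Lemma \ref{ap} and \eqref{psi}, there are $\gg_K|A|$ elements $x\in A^2$ with $\|x\psi-\psi\|_2\leq\frac12$. For these we have $\langle x\psi,\psi\rangle\geq\frac78$. Hence $J(\phi)\geq J(\psi)\gg_K1$.

The Lagrange multiplier rule gives $\lambda\phi=\int_{A^4}\omega(x)^2\,x\psi\,dx$ for some real $\lambda$. Taking the inner product with $\phi$ shows that $\lambda\geq J(\phi)\gg_K1$. In particular $\phi$ is supported on $A^6$. All of this holds for any maximiser.

Pick $x_0\in A^4$ with $\omega(x_0)>0$. If $x\in A^4$ and $\omega(x)>0$, then $x_0^{-1}x\in A^4$ by Lemma \ref{overlap}, and $\langle x_0^{-1}x\psi,x_0^{-1}\phi\rangle=\langle x\psi,\phi\rangle$. So $J(x_0^{-1}\phi)\geq J(\phi)$, and $x_0^{-1}\phi$ is also a maximiser. Replacing $\phi$ by it, we may assume that $\omega(\id)>0$. Lemma \ref{overlap} now shows that $\omega$ vanishes outside $A^4$, and \eqref{el} follows.
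\end{proof}

\textsc{A space of bounded dimension.} For a function $c$ supported on $A^{12}$, define a symmetric operator on $\HH$ by
\[ T_cv:=\int c(x)\langle x\psi,v\rangle\,x\psi\,dx.\]
Its operator norm is at most $\int|c|$. The operator $T:=T_\omega$ is positive semidefinite with trace $\int\omega\leq K^3$, so it has at most $8K^3/\lambda$ eigenvalues that are at least $\lambda/8$. Consequently $[\lambda/8,\lambda/4]$ contains an open interval of some length $\gamma\gg_K1$ which is free of eigenvalues.

Let $\tau_1,\dots,\tau_m$ be the eigenvalues above this interval, counted with multiplicity, so that $m=O_K(1)$. Let $v_1,\dots,v_m$ be corresponding orthonormal eigenvectors, and let $\Pi$ be the orthogonal projection onto their span. Then
\begin{equation}\label{tail}
\langle Tv,v\rangle\leq K^3\|\Pi v\|_2^2+\tfrac\lambda4\|v\|_2^2\qquad(v\in\HH).
\end{equation}
Put $v_0:=\phi$. By \eqref{el} and the equation $v_i=\tau_i^{-1}Tv_i$, each of $v_0,\dots,v_m$ has the form
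\begin{equation}\label{smooth}
v_i=\int_{A^4}c_i(x)\,x\psi\,dx,\qquad|c_i(x)|\leq8/\lambda.
\end{equation}
In particular they are all supported on $A^6$. For $g\in A^8$ define
\[ E(g):=\big(\langle gv_i-v_i,v_j\rangle\big)_{0\leq i,j\leq m},\qquad\Delta(g):=\Big(\sum_{i=0}^m\|gv_i-v_i\|_2^2\Big)^{1/2}.\]
We regard $E(g)$ as a vector in $\R^d$, where $d:=(m+1)^2$. Observe that $E(g^{-1})$ is the transpose of $E(g)$, that $\Delta(g^{-1})=\Delta(g)$, and that $|E(g)|\leq\sqrt{m+1}\,\Delta(g)$. The converse of this last inequality is the key to the paper.

\begin{lemma}[Matrix coefficients control displacement]\label{key}
For all $g\in A^8$ we have $\Delta(g)\ll_K|E(g)|$.
\end{lemma}

\begin{proof}
Put $\xi:=g\phi-\phi$ and $\xi':=g^{-1}\phi-\phi$. These vectors have the same norm. The functions $\omega$ and $g\omega$ are supported on $A^{12}$, and on that set $(g\omega)(x)=(\langle x\psi,g\phi\rangle-\frac34)_+$. Therefore
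\begin{equation}\label{lip}
|(g\omega)(x)-\omega(x)|\leq|\langle x\psi,\xi\rangle|\qquad(x\in A^{12}).
\end{equation}

We first treat $v_0$. Subtract \eqref{el} from its translate by $g$, take the inner product with $\xi$, and apply \eqref{lip}. This gives
\begin{align*}
\lambda\|\xi\|_2^2&=\int\big((g\omega)(x)^2-\omega(x)^2\big)\langle x\psi,\xi\rangle\,dx\\
&\leq\int\big((g\omega)(x)+\omega(x)\big)\langle x\psi,\xi\rangle^2\,dx=\langle T\xi',\xi'\rangle+\langle T\xi,\xi\rangle.
\end{align*}
In the last step we substituted $x=gy$ in the first summand and used $g^{-1}\xi=-\xi'$. The coordinates of $\Pi\xi$ and $\Pi\xi'$ in the basis $v_1,\dots,v_m$ are the entries $E(g)_{0j}$ and $E(g)_{j0}$ respectively. So \eqref{tail} yields $\lambda\|\xi\|_2^2\leq K^3|E(g)|^2+\frac\lambda2\|\xi\|_2^2$, and hence
\begin{equation}\label{xi}
\|\xi\|_2\leq(2K^3/\lambda)^{1/2}|E(g)|.
\end{equation}

Now let $1\leq i\leq m$. A change of variables shows that $T_{g\omega}(gv_i)=gTv_i=\tau_i\,gv_i$. The function $\omega-g\omega$ has at most $2K^3|A|$ points in its support, and is bounded by $\|\xi\|_2$ because of \eqref{lip}. Thus
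\[ \|(T-\tau_i)gv_i\|_2=\|T_{\omega-g\omega}(gv_i)\|_2\leq2K^3\|\xi\|_2.\]
The operator $T$ commutes with $\Pi$, and its eigenvalues on $\ker\Pi$ are at most $\tau_i-\gamma$. It follows that
\[ \|(1-\Pi)(gv_i-v_i)\|_2=\|(1-\Pi)gv_i\|_2\leq2K^3\gamma^{-1}\|\xi\|_2.\]
On the other hand $\|\Pi(gv_i-v_i)\|_2\leq|E(g)|$ by the definition of $E$. Together with \eqref{xi}, these bounds give $\|gv_i-v_i\|_2\ll_K|E(g)|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
Let $C_1\geq1$ be an admissible constant in Lemma \ref{key}, and set $D:=20C_1^2E$. Property (i) of Definition \ref{chart} is clear.

If $g\in B(1)$ then $\|g\phi-\phi\|_2\leq\Delta(g)\leq\frac1{20}$. Since $\langle g\psi,g\phi\rangle=\langle\psi,\phi\rangle>\frac34$, we get
\[ \langle\psi,\phi\rangle+\langle g\psi,\phi\rangle>\tfrac32-\tfrac1{20}>\sqrt2.\]
So $g\in A^4$ by Lemma \ref{overlap}, which is (ii).

For $g,h\in A^4$, the $(i,j)$ entry of $E(gh)-E(g)-E(h)$ is
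\begin{equation}\label{second}
\langle(g-1)(h-1)v_i,v_j\rangle=\langle hv_i-v_i,\,g^{-1}v_j-v_j\rangle.
\end{equation}
Hence $|E(gh)-E(g)-E(h)|\leq\Delta(g)\Delta(h)\leq C_1^2|E(g)||E(h)|$. Multiplying by $20C_1^2$ gives (iii).

Finally, \eqref{psi} and \eqref{smooth} show that each $v_i$ is the convolution with $1_A$ of the function $\int_{A^4}c_i(x)\,xf_0\,dx$. This function is supported on $A^5$ and has norm at most $8K^{7/2}/\lambda$. Since $\|g\|\ll_K\Delta(g)$, Lemma \ref{ap} gives $|B(t)|\gg_{K,t}|A|$.
\end{proof}

\section{Gleason-type estimates}\label{gleason-sec}

From now on $D$ is any chart of dimension $d$. The parameter $K$ plays no further part in the proof.

\begin{lemma}[Products and commutators]\label{gl}
\leavevmode
\begin{enumerate}
\item Let $g_1,\dots,g_n\in A^8$, and suppose that $s:=\sum_i\|g_i\|\leq\frac12$. Then $g_1\cdots g_n$ is well-defined and lies in $B(2s)$, and
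\[ \Big|D(g_1\cdots g_n)-\sum_iDg_i\Big|\leq2s^2.\]
\item If $g,h\in B(\frac1{10})$, then $\|[g,h]\|\leq4\|g\|\|h\|$ and $\|g^h\|\leq2\|g\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (i) by induction on $n$, the case $n\leq1$ being trivial. Every proper block of consecutive factors has a well-defined product in $B(2s)\subseteq A^4$. So the whole product is well-defined and lies in $A^8$ (see Appendix \ref{local-sec}). By Definition \ref{chart}(iii) and telescoping, the error is at most $\sum_{k\geq2}\|g_1\cdots g_{k-1}\|\|g_k\|\leq2s^2$. Hence $\|g_1\cdots g_n\|\leq s+2s^2\leq2s$.

For (ii), put $c:=[g,h]$. By (i) we have $c\in B(1)$ and $\|hg\|\leq\frac25$. Since $gh=(hg)c$,
\[ \|c\|\leq|D(gh)-D(hg)|+\|hg\|\|c\|\leq2\|g\|\|h\|+\tfrac25\|c\|.\]
This proves the first bound. The second follows, because $g^h=gc$ has norm at most $\|g\|+\|c\|+\|g\|\|c\|$.
\end{proof}

By Lemma \ref{gl}, the set $H:=B(0)$ is a finite subgroup normalised by $B(\frac1{10})$. By Definition \ref{chart}(iii), $D(gh)=D(hg)=Dg$ for $g\in B(1)$ and $h\in H$. The set $W:=B(\frac1{200})$ therefore satisfies $WH=HW=W$, and also $W^6\subseteq B(\frac1{10})$. So we may form the local quotient
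\[ \pi:W\to\Gamma:=W/H.\]
Both $D$ and $\|\cdot\|$ descend to the finite set $\Gamma$, where only the identity has norm zero.

\begin{remark}[Bounded exponent]
If $g^e=\id$ and $\|g\|\leq1/(4e)$, then Lemma \ref{gl}(i) gives $e\|g\|\leq2e^2\|g\|^2$, so $g\in H$. Thus in a group of exponent $e$, Theorem \ref{exist} already provides a subgroup $H\subseteq A^4$ with $|H|\gg_{K,e}|A|$. This is an effective proof of the kind asked for in \cite{jkr}.
\end{remark}

Call a product of elements of $\Gamma$ \emph{short} if the norms of its factors add up to at most $\frac1{400}$. A short product is well-defined in $\Gamma$, since on lifting it all its blocks lie in $W$. The estimates of Lemma \ref{gl} hold for short products, and we may regroup and cancel in them as in a group. Every product formed below is short.

The \emph{weight} $\wt(w)$ of a word $w$ in letters $u_1^{\pm1},\dots,u_k^{\pm1}\in\Gamma$ is the sum of the norms of its letters. We use the same symbol for a word and its value. Let $n_i$ be the sum of the exponents of $u_i$ in $w$. Definition \ref{chart}(iii) gives $|D(u^{-1})+Du|\leq\|u\|^2$, so Lemma \ref{gl}(i) implies that
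\begin{equation}\label{lin}
\Big|D(gw)-Dg-\sum_in_iDu_i\Big|\leq3\big(\|g\|+\wt(w)\big)^2
\end{equation}
whenever $\|g\|+\wt(w)\leq\frac1{400}$.

\section{A reduced basis}\label{basis-sec}

\begin{proposition}[Reduced basis]\label{basis}
There are $L=O_d(1)$ with $L\geq1$, an integer $0\leq r\leq d$, and elements $u_1,\dots,u_r\in\Gamma\setminus\{\id\}$ with the following properties.
\begin{enumerate}
\item \textup{(Independence)} $\sum_i|t_i|\|u_i\|\leq L\,\big|\sum_it_iDu_i\big|$ for all reals $t_1,\dots,t_r$.
\item \textup{(Generation)} Each $g\in\Gamma$ with $\|g\|\leq1/(400L)$ is a word in $u_1^{\pm1},\dots,u_r^{\pm1}$ of weight at most $L\|g\|$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $L_0:=1$ and $L_{k+1}:=100L_k^7$. Suppose that $u_1,\dots,u_k$ have been chosen, where $k\geq0$. Let $V_k$ be the span of $Du_1,\dots,Du_k$, and set
\[ \rho_k(g):=\operatorname{dist}(Dg,V_k),\qquad R_k:=\{g\in\Gamma:\|g\|\leq L_k\rho_k(g)\}.\]
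If $R_k=\{\id\}$, stop and put $r:=k$. Otherwise let $u_{k+1}$ minimise $\rho_k$ on the finite set $R_k\setminus\{\id\}$.

The unit vector $Du_{k+1}/\|u_{k+1}\|$ is at distance at least $1/L_k$ from $V_k$. So the process stops with $r\leq d$, and the $r$ unit vectors span a parallelepiped of $r$-dimensional volume at least $(L_0\cdots L_d)^{-1}$. Each of them is then at least this far from the span of the others. This gives (i) with $L:=dL_0\cdots L_d$.

Since $R_r=\{\id\}$, part (ii) follows from the case $k=r$ of the next statement.
\begin{quote}
$(*_k)$ Each $g\in\Gamma$ with $\|g\|\leq1/(400L_k)$ can be written as $g'w$, where $g'\in R_k$, $w$ is a word in $u_1^{\pm1},\dots,u_k^{\pm1}$, and $\|g'\|+\wt(w)\leq L_k\|g\|$.
\end{quote}
This is trivial for $k=0$, as $R_0=\Gamma$. Assume it for some $k<r$, and write $\ell:=L_k$ and $u:=u_{k+1}$.

\emph{One reduction step.} Suppose that
\begin{equation}\label{reducible}
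h\in R_k,\qquad\|h\|\leq10^{-4}\ell^{-5},\qquad\rho_{k+1}(h)<\tfrac18\rho_k(h).
\end{equation}
We claim that $h=h'w$ for some $h'\in R_k$ and some word $w$ in $u_1^{\pm1},\dots,u_{k+1}^{\pm1}$, with
\begin{equation}\label{reduced}
\rho_k(h')\leq\tfrac34\rho_k(h),\qquad\|h'\|+\wt(w)\leq8\ell^2\|h\|.
\end{equation}

Write the orthogonal projection of $Dh$ to $V_{k+1}$ as $t\,Du+v$ with $v\in V_k$, and let $n$ be an integer nearest to $t$. Then $|t|\rho_k(u)\leq\|h\|$ and $|n|\leq2|t|$. As $u\in R_k$, it follows that $|n|\|u\|\leq2\ell\|h\|$, and so $\|hu^{-n}\|\leq6\ell\|h\|$. By $(*_k)$ we can write $hu^{-n}=h'w'$ with $h'\in R_k$ and $\|h'\|+\wt(w')\leq6\ell^2\|h\|$. The word $w:=w'u^n$ then satisfies the second bound in \eqref{reduced}.

By \eqref{lin}, the vector $Dh-Dh'-nDu$ is within distance
\[ 192\ell^4\|h\|^2\leq192\ell^5\|h\|\rho_k(h)\leq\tfrac18\rho_k(h)\]
of $V_k$. Also $h\neq\id$, so $\rho_k(u)\leq\rho_k(h)$ by the choice of $u$. Hence
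\[ \rho_k(h')\leq|t-n|\rho_k(u)+\rho_{k+1}(h)+\tfrac18\rho_k(h)\leq\big(\tfrac12+\tfrac18+\tfrac18\big)\rho_k(h),\]
which proves the claim.

\emph{Iteration.} Let $\|g\|\leq1/(400L_{k+1})$, and use $(*_k)$ to write $g=h_0w_0$. For as long as $\rho_{k+1}(h_j)<\frac18\rho_k(h_j)$, use the claim to write $h_j=h_{j+1}w_{j+1}$. At each stage
\[ \|h_j\|\leq\ell\rho_k(h_j)\leq\ell(\tfrac34)^j\|h_0\|\leq\ell^2(\tfrac34)^j\|g\|,\]
so the size condition in \eqref{reducible} continues to hold. Since $\rho_k(h_j)$ strictly decreases and $\Gamma$ is finite, the process stops at some $h_j$. This element satisfies $\|h_j\|\leq8\ell\rho_{k+1}(h_j)$, so it lies in $R_{k+1}$. Moreover $g=h_jw_j\cdots w_0$, and
\[ \|h_j\|+\sum_{i=0}^j\wt(w_i)\leq(\ell^2+\ell+32\ell^4)\|g\|\leq L_{k+1}\|g\|.\]
This proves $(*_{k+1})$.
\end{proof}

\section{Proof of the main theorem}\label{end-sec}

It remains to prove Theorem \ref{nil}. Take $u_1,\dots,u_r$ and $L$ from Proposition \ref{basis}, and reorder them so that
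\[ \|u_1\|\geq\dots\geq\|u_r\|.\]
Put $\eps:=10^{-4}/L$. By a \emph{$j$-word} we mean a word in $u_j^{\pm1},\dots,u_r^{\pm1}$. The only $(r+1)$-word is the empty one.

\begin{lemma}[Commutators use shorter letters]\label{drop}
Let $y\in\Gamma$ satisfy $\|y\|\leq\eps$.
\begin{enumerate}
\item If $a=u_j^{\pm1}$ has norm at most $\eps$, and $\|z\|\leq2\eps$, then $[a,y]^z$ equals a $(j+1)$-word of weight at most $8L\|a\|\|y\|$. This weight is less than $\|a\|$.
\item If $j\leq r$ and $w$ is a $j$-word of weight at most $\eps$, then $[w,y]$ and $[y,w]$ equal $(j+1)$-words of weight at most $\wt(w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{gl}(ii) we have $\|[a,y]^z\|\leq8\|a\|\|y\|$. Proposition \ref{basis}(ii) writes this element as a word of weight at most $8L\|a\|\|y\|<\|u_j\|$. None of $u_1,\dots,u_j$ can occur in such a word. This proves (i).

If $w=a_1\cdots a_n$, then repeated use of the identity $[ab,y]=[a,y]^b[b,y]$ gives
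\[ [w,y]=\prod_{i=1}^n[a_i,y]^{a_{i+1}\cdots a_n}.\]
Apply (i) to each factor, and note that $[y,w]=[w,y]^{-1}$.
\end{proof}

\begin{lemma}[Collection]\label{collect}
A $j$-word $w$ of weight at most $2^{-r}\eps$ equals an ordered product $u_j^{n_j}\cdots u_r^{n_r}$ of weight at most $2^r\wt(w)$. Here $n_j$ is the sum of the exponents of $u_j$ in $w$.
\end{lemma}

\begin{proof}
Suppose first that $j\leq r$ and $\wt(w)\leq\eps/2$. We show, by induction on the length of $w$, that $w=u_j^{n_j}w'$ for a $(j+1)$-word $w'$ with
\[ |n_j|\|u_j\|+\wt(w')\leq2\wt(w).\]
Remove the first letter $a$ of $w$, and write the rest as $yw''$ in this form. Here $y$ is a power of $u_j$, and $\|y\|\leq2\wt(w)\leq\eps$. If $a=u_j^{\pm1}$, absorb it into $y$. Otherwise write $ay=y\,a[a,y]$. By Lemma \ref{drop}(i), $a[a,y]$ equals a $(j+1)$-word of weight at most $2\|a\|$. This completes the induction.

Now apply the same procedure to $w'$, and continue. There are at most $r$ rounds, and each at most doubles the total weight.
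\end{proof}

\begin{proof}[Proof of Theorem \ref{nil}]
Put $C:=(2^{d+1}d)^d$ and $\delta:=\eps/(dC)$. Let $u_q,\dots,u_r$ be those basis elements of norm at most $\delta$; there may be none. Set
\[ N_i:=\delta/\|u_i\|\geq1,\qquad Q:=P(u_q,\dots,u_r;N_q,\dots,N_r),\qquad P:=\pi^{-1}(Q).\]
The words defining $Q$ have weight at most $r\delta$, and $2r\delta\leq2^{-r}\eps$. So $Q$ is well-defined in $\Gamma$, and $P\subseteq W\subseteq B(1)$.

\emph{Size.} An element of $\Gamma$ of norm at most $\delta/L$ is a word of weight at most $\delta$. Such a word involves only $u_q,\dots,u_r$, and uses $u_i^{\pm1}$ at most $N_i$ times. Hence $B(\delta/L)\subseteq P$.

\emph{Step.} By Lemma \ref{drop}(ii) and induction on the degree, every iterated commutator of $u_q,\dots,u_r$ is well-defined and equals a word of weight at most $\delta$. If its degree is at least $2^k$, where $1\leq k\leq r$, then one of its two entries has degree at least $2^{k-1}$. So, by the same lemma and induction on $k$, the word may be taken to be a $(k+1)$-word. In particular all iterated commutators of degree at least $2^r$ are trivial, and $Q$ is a nilprogression of step at most $2^d$.

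\emph{Upper-triangular form.} Let $q\leq i<j\leq r$. By Lemma \ref{drop}(i), the commutator $[u_i^{\pm1},u_j^{\pm1}]=[u_j^{\pm1},u_i^{\pm1}]^{-1}$ equals a $(j+1)$-word of weight at most
\[ 8L\|u_i\|\|u_j\|=\frac{8L\delta^2}{N_iN_j}\leq\frac{\delta}{N_iN_j}.\]
This word uses $u_l^{\pm1}$ at most $N_l/(N_iN_j)$ times, as required. The progression appearing in Definition \ref{normal}(i) is well-defined, since its words have weight at most $rC\delta\leq\eps$.

\emph{Local properness.} Suppose that $u_q^{n_q}\cdots u_r^{n_r}=u_q^{n'_q}\cdots u_r^{n'_r}$ with $|n_i|,|n'_i|\leq N_i$, and that $j$ is the first index with $n_j\neq n'_j$. Then
\[ (u_j^{n'_j}\cdots u_r^{n'_r})^{-1}u_j^{n_j}\cdots u_r^{n_r}\]
is a $j$-word of weight at most $2r\delta$ whose value is $\id$. By Lemma \ref{collect} it equals an ordered product $u_j^{k_j}\cdots u_r^{k_r}$ with $k_j=n_j-n'_j\neq0$, whose weight $s$ satisfies $0<s\leq\eps$. Proposition \ref{basis}(i) and \eqref{lin} give
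\[ s\leq L\Big|\sum_ik_iDu_i\Big|\leq3Ls^2.\]
This is impossible, because $3L\eps<1$.

\emph{Volume bound.} The previous paragraph shows that $|Q|\geq\prod_i(2\lfloor N_i\rfloor+1)$. By Lemma \ref{collect}, each element of $Q$ equals $u_q^{n_q}\cdots u_r^{n_r}$ for some $|n_i|\leq2^rrN_i$. Since $N_i\geq1$, it follows that
\[ |Q|\leq\prod_i(2^{r+1}rN_i+1)\leq C\prod_i(2\lfloor N_i\rfloor+1).\]
Thus $Q$ is in $C$-normal form. This proves Theorem \ref{nil}, and with it Theorems \ref{main} and \ref{simple}.
\end{proof}

\begin{remark}[Size of the constants]\label{bounds}
Let $K\geq2$. The first use of Lemma \ref{ap} gives $\lambda^{-1}\leq\exp(K^{O(1)})$. The quantities $\gamma^{-1}$, $d$ and $C_1$ are bounded by polynomials in $K$ and $\lambda^{-1}$, so the rank of $P$ is at most $\exp(K^{O(1)})$. Since $L_k\leq100^{7^k}$, the numbers $L$, $C$ and $\delta^{-1}$ are at most $\exp\exp(O(d))$. The second use of Lemma \ref{ap}, to bound $|B(\delta/L)|$ from below, then gives
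\[ |A|/|P|\leq\exp\exp\exp\exp(K^{O(1)}).\]
A bound of the same shape holds for the number of cosets in Theorem \ref{simple}. We have not tried to optimise it.
\end{remark}

\appendix

\section{Local groups}\label{local-sec}

We follow the conventions of \cite[Appendix B]{bgt}. Topology plays no role here, so all local groups are discrete.

A \emph{local group} is a set with an element $\id$, an everywhere defined inversion and a partially defined product. The axioms are that $\id\,g=g\,\id=g$ and $gg^{-1}=g^{-1}g=\id$ for all $g$, and that $(gh)k=g(hk)$ whenever both sides exist. A product $g_1\cdots g_n$ is \emph{well-defined} if one can assign a value $g_{[i,j]}$ to each block of consecutive factors so that $g_{[i,i]}=g_i$ and $g_{[i,j]}g_{[j+1,k]}=g_{[i,k]}$ for all $i\leq j<k$. A product of sets is well-defined if all the corresponding products of elements are.\vspace{11pt}

\textsc{Bounded products.} Let $A$ be an approximate group. In words of at most $200$ letters from $A$ we may regroup freely, and insert or delete adjacent inverse letters. If $x=a_1\cdots a_k$ and $y=a_k^{-1}\cdots a_1^{-1}$ with $k\leq100$, then $xy=\id$, and so $x^{-1}=x^{-1}(xy)=(x^{-1}x)y=y$. In particular $A^{30}$ is \emph{cancellative}: left and right cancellation hold for its elements, as does the rule $(gh)^{-1}=h^{-1}g^{-1}$. This justifies the manipulations in \S\S\ref{ap-sec}--\ref{chart-sec}.\vspace{11pt}

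\textsc{Long products.} Suppose that $n\geq2$ and that every proper block of $g_1\cdots g_n$ is well-defined, with value in $A^4$. Each product $g_{[1,j]}g_{[j+1,n]}$ with $1\leq j<n$ then exists and lies in $A^8$. For $j<k<n$, associativity for three elements of $A^4$ gives
\[ g_{[1,j]}g_{[j+1,n]}=g_{[1,j]}g_{[j+1,k]}g_{[k+1,n]}=g_{[1,k]}g_{[k+1,n]}.\]
So $g_1\cdots g_n$ is well-defined. This is the fact used in Lemma \ref{gl}.\vspace{11pt}

\textsc{Quotients.} Let $H$ be a finite subgroup of a local group, normalised by a cancellative symmetric set $U\supseteq H$. Let $W\supseteq H$ be a symmetric set with $W^6\subseteq U$ and $WH=HW=W$. The \emph{local quotient} $W/H$ consists of the cosets $gH=Hg$ with $g\in W$. The inverse of $gH$ is $g^{-1}H$, and the product $(gH)(g'H):=gg'H$ is defined when $gg'\in W$. Neither this condition nor the value depends on the representatives, because $ghg'h'=gg'(h^{g'}h')$ for $h,h'\in H$. The quotient map is $\pi(g):=gH$. A well-defined product all of whose blocks lie in $W$ projects to a well-defined product in $W/H$. In \S\ref{gleason-sec} we use this with $U=B(\frac1{10})\subseteq A^4$.

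\end{document}
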